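\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\def\Pr{\mathbb P}
\def\Esp{\mathbb E}
\def\Zd{\mathbb Z^d}
\def\Ind{\mathbf 1}
\def\mcf{\mathcal F}
\def\mcg{\mathcal G}
\def\mcb{\mathcal B}

\title[Sublinear VRRW: a collapse transition]{Sublinearly vertex reinforced random walks on $\Zd$: a collapse transition at exponent $1/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the vertex reinforced random walk on $\Zd$, $d\ge1$, with a nondecreasing weight $W(k)=\beta k^\alpha+O(1)$, where $0<\alpha<1$ and $\beta>0$.
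We prove that for $\alpha>1/2$ the walk almost surely visits only $n^{o(1)}$ sites in $n$ steps, whatever the dimension and however small $\beta$ is.
For $\alpha<1/2$ it visits at least a positive power of $n$.
The boundary of the phase in which the range exponent vanishes is thus the line $\alpha=1/2$.
The proof has two parts.
A time reversal shows, with no mixing assumption, that away from a sparse set the local times follow a differential equation which blows up when $\alpha>1/2$.
A Lyapunov function for this equation and a packing argument then show that a walk with a large range has had too many occasions to be trapped.
\end{abstract}

\maketitle

\section{Introduction}

This paper does two things. It gives a way to approximate a vertex reinforced random walk on $\Zd$ by a differential equation without knowing anything about its mixing. It then uses this approximation to find the exponent at which sublinear reinforcement makes the walk collapse.

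By collapse we mean that the number of sites visited in $n$ steps grows more slowly than every power of $n$. This is the natural substitute for localization on a finite set when the reinforcement is too weak to stop the walk altogether.

Let $W:\mathbb N\to(0,\infty)$ be a nondecreasing function such that
\begin{equation}\label{eq:W}
W(k)=\beta k^\alpha+O(1),\qquad\text{with } 0<\alpha<1 \text{ and } \beta>0 .
\end{equation}
The usual examples are $W(k)=(k+a)^\alpha$ with $a>0$, and $W(k)=1+\beta k^\alpha$.
The {\it vertex reinforced random walk} (VRRW) on $\Zd$ starts from $X_0=0$ and moves according to
\begin{equation}\label{eq:vrrw}
\Pr(X_{n+1}=y\mid X_0,\dots,X_n)=\frac{W(Z_n(y))}{\sum_{y'\sim X_n}W(Z_n(y'))}\,\Ind_{y\sim X_n},
\end{equation}
where $Z_n(y)$ counts the visits to $y$ at times $0,\dots,n$. Its {\it range} is $R_n=\{X_0,\dots,X_n\}$.

The model goes back to R.~Pemantle \cite{Pem}. With linear weights, the walk on $\mathbb Z$ ends up on five sites \cite{PV,Tar}, and on general graphs it localizes with positive probability \cite{Vol01,BT}. Superlinear weights are treated in \cite{BRS,CT}.

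For the weights \eqref{eq:W}, the published results that we know of concern $d=1$. S.~Volkov \cite{Vol06} showed that the range is infinite. For $\alpha<1/2$, a zero--one law was proved by B.~Schapira \cite{Sch}, and recurrence by J.~Chen and G.~Kozma \cite{CK} and by A.~Singh \cite{Sin}. Recently S.~Qin \cite{Qin} proved recurrence for all $\alpha<1$. These works rely on the order structure of $\mathbb Z$.

In higher dimension the problem is to find for which parameters the walk concentrates. B.~Koo and E.~Ju \cite{KJ} report numerical evidence of a transition between a spread and a concentrated occupation on $\mathbb Z^2$, and point out that its mechanism and its phase boundary are not understood. From simulations of the range exponent on trees, they suggest a phase diagram that depends on both $\alpha$ and $\beta$. Our main result locates, in every dimension, the boundary of the phase where this exponent is zero. It depends neither on $\beta$ nor on $d$.

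\begin{theorem}\label{th:main}
Let $d\ge1$ and let $W$ satisfy \eqref{eq:W}. There is $c>0$ such that the following holds.
\begin{enumerate}
\item\label{main:sup} When $\alpha>1/2$, for every $\gamma>0$ and all large $n$,
$$\Pr(|R_n|\ge n^\gamma)\le e^{-c\log^2n}.$$
In particular $|R_n|=n^{o(1)}$ a.s., and $\Esp|R_n|=n^{o(1)}$.
\item\label{main:sub} When $\alpha<1/2$, for all large $n$,
$$\Pr\Big(|R_n|\le n^{\frac{1-2\alpha}{3-2\alpha}}(\log n)^{-2}\Big)\le e^{-c\log^2n}.$$
\end{enumerate}
\end{theorem}

The substance of the theorem is \eqref{main:sup}. Assertion \eqref{main:sub} is a short by-product, included to show that the threshold is sharp. It follows from \eqref{main:sup} that a.s.\ $\max_{k\le n}|X_k|=n^{o(1)}$, and that the most visited site receives $n^{1-o(1)}$ visits. This holds even when $d\ge3$ and $W(k)=1+\beta k^\alpha$ with $\beta$ tiny, although the walk then follows a transient simple random walk for a long time.

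One ingredient is a much stronger bound, which holds with positive probability.

\begin{theorem}\label{th:trap}
When $\alpha>1/2$, there are $c_*>0$ and $n_*$ such that
$$\Pr\big(|R_n|\le(\log n)^{2/3}\text{ for all }n\ge n_*\big)\ge c_*.$$
This remains true, with the same constants, for any initial local times $Z_0\le1$.
\end{theorem}

To pass from positive probability to probability one, one wants the walk to try this trap again and again in fresh territory, as in \cite{PV,Vol01}. The obstacle is that the walk might enter fresh territory only next to very heavy sites, which pull it back at once. To rule this out we must describe the local times in an arbitrary trace, and not only near a single trap.

On a finite graph, the occupation measure of a VRRW follows an ordinary differential equation (ODE) with a Lyapunov function \cite{Pem,Ben,BRS}. The usual proof solves a Poisson equation for the walk with frozen weights, and so needs a control of its mixing. We have no such control. Instead we compare the walk with a walk run backwards whose weights decrease, a discrete relative of the reversed process of C.~Sabot and P.~Tarr\`es \cite{ST}. This shows that neighboring sites carry nearly synchronous clocks. Read with these clocks, the weights follow the ODE $\dot u_x=\sum_{y\sim x}u_y^p$, where $p=\alpha/(1-\alpha)$. This ODE blows up exactly when $\alpha>1/2$.

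We study the blow-up with two tools from parabolic equations: the similarity variables and energy of Y.~Giga and R.~Kohn \cite{GK}, and an exponential weight as in \cite{GR}.

Theorem~\ref{th:main} says nothing on the line $\alpha=1/2$ itself. It also stops short of the following statement, which we do not prove.

\begin{conjecture}
When $\alpha>1/2$, a.s.\ the VRRW on $\Zd$ spends a positive fraction of its time at every site.
\end{conjecture}

Section~\ref{sec:not} fixes the notations. In Section~\ref{sec:clocks} the clocks are defined and the approximation by an ODE is stated and proved. Section~\ref{sec:collapse} contains its applications. The Lyapunov function is given in Section~\ref{sec:lyap}, and Theorem~\ref{th:trap} is proved in Sections~\ref{sec:peaks} and~\ref{sec:trap}. The obstacle described above is removed in Sections~\ref{sec:halo} and~\ref{sec:corridors}, which are the core of the argument. Theorem~\ref{th:main} is proved in Section~\ref{sec:end}.

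\section{Notations}\label{sec:not}

We write $|x|$ for the $\ell^1$ norm, $x\sim y$ when $|x-y|=1$, and $B(x,r)=\{y\in\Zd:|x-y|\le r\}$. For $f:\Zd\to\mathbb R$ we set $Af_x=\sum_{y\sim x}f_y$. Powers of a function are taken sitewise. The natural filtration of the walk is $(\mcf_k)$.

The walk may be started from any site and from any bounded initial local times $\zeta:\Zd\to\mathbb N$. It then obeys \eqref{eq:vrrw} with $Z_k(x)=\zeta(x)+|\{1\le j\le k:X_j=x\}|$. The pair $(X_k,Z_k)$ is a Markov chain. We set
$$F=\{x:\zeta(x)\ge2\}.$$
For the walk of Theorem~\ref{th:main}, $\zeta=\Ind_{\{0\}}$ and $F=\emptyset$.

The letters $c$ and $C$ stand for positive constants depending only on $d$ and $W$, whose values may change. The integer $n$ is always large enough in terms of $d$, $W$ and the parameters that have been fixed. Terms $o(1)$ are deterministic and refer to $n\to\infty$.

When $\alpha>1/2$ we set
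$$p=\frac{\alpha}{1-\alpha}>1,\quad q=p+1,\quad m=\frac1{p-1},\quad
\rho=\Big\lceil\frac{\log\log n}{\log p}\Big\rceil,\quad \Lambda=(\log n)^{2d+10}.$$
Note that $mp=m+1$ and $\log n\le p^\rho\le p\log n$.

\section{The clocks of a reinforced walk}\label{sec:clocks}

\subsection{Definitions}

Throughout this section $\zeta\le n$, and $N\le n$ is an integer called the {\it horizon}. For real $t\ge0$, set $X_t=X_{\lfloor t\rfloor}$ and
$$W_x(t)=W(Z_{\lfloor t\rfloor}(x)),\qquad S_x(t)=\sum_{y\sim x}W_y(t),\qquad \omega_{xy}(t)=W_x(t)W_y(t).$$
These functions are nondecreasing in $t$. Each site carries two clocks, which run only while the walk is there:
$$s_x(t)=\int_0^t\frac{\Ind_{X_r=x}}{W_x(r)S_x(r)}\,dr,\qquad T_x(t)=\int_0^tW_x\,ds_x .$$
A visit to $x$ before time $n$ increases $s_x$ by an amount between $n^{-2}$ and $C$. The {\it remaining time} of $x$ is
$$\tau_x(t)=s_x(N)-s_x(t),\qquad 0\le t\le N.$$

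For $x\sim y$ and an interval $I$, let $Q_{xy}(I)=\int_I\omega_{xy}\,ds_x$. This is the compensator of the number of jumps from $x$ to $y$. The {\it imbalance} of the edge $\{x,y\}$ is
$$b_{xy}=b_{xy}(N)=\sup_{I\subset[0,N]}\frac{|Q_{xy}(I)-Q_{yx}(I)|}{1+\sqrt{Q_{xy}(I)+Q_{yx}(I)}}\;.$$
It is zero when neither $x$ nor $y$ belongs to $R_N$.

\subsection{Main results of Section~\ref{sec:clocks}}

The first result holds for all $\alpha\in(0,1)$. It says that the remaining times agree across most edges.

\begin{theorem}\label{th:balance}
With probability at least $1-e^{-c\log^2n}$,
\begin{equation}\label{eq:sumb}
\sum_{\{x,y\}:\,x\sim y}b_{xy}(N)\le|R_N|\log^2n\qquad\text{for all }N\le n.
\end{equation}
Moreover, for every trajectory, all $x\sim y$ and all $t\in[0,N]$,
\begin{equation}\label{eq:sync}
\big|\sqrt{\tau_x(t)}-\sqrt{\tau_y(t)}\big|\le\frac{C(1+b_{xy})}{\sqrt{\omega_{xy}(t)}}\;.
\end{equation}
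\end{theorem}

Suppose now that $\alpha>1/2$. Multiplying $W$ by a constant does not change the walk, so we take $\beta=(1-\alpha)^{-\alpha}$. The {\it level} of $x$ is
$$u_x(t)=W_x(t)^{1/p}.$$
The ratio of $1+Z_k(x)$ to $u_x(k)^q$ stays between $c$ and $C$.

\begin{lemma}\label{lem:level}
With probability at least $1-e^{-c\log^2n}$,
\begin{equation}\label{eq:level}
|u_x(t)-u_x(0)-AT_x(t)|\le\log^2n\qquad\text{for all }x\in\Zd\text{ and }t\le n.
\end{equation}
\end{lemma}

\begin{definition}
We denote by $\mcg_n$ the event that \eqref{eq:sumb} and \eqref{eq:level} hold. A site $x$ is {\rm regular} if $b_{xy}\le(\log n)^{d+4}$ for all $y\sim x$. A set is regular if all its sites are.
\end{definition}

We now describe each site as a function of its own remaining time. Set $\bar u_x(\tau)=u_x(k)$ when $\tau_x(k+1)\le\tau<\tau_x(k)$ for an integer $k<N$, and $\bar u_x(\tau)=0$ when $\tau\ge s_x(N)$. Set also
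$$\bar T_x(\tau)=\int_\tau^\infty\bar u_x(\sigma)^p\,d\sigma,\qquad f_x(\tau)=u_x(0)\,\Ind_{x\in F}\,\Ind_{\tau<s_x(N)} .$$
The functions $\bar u_x$ and $\bar T_x$ are nonincreasing. We have $\bar T_x(\tau_x(t))=T_x(t)$, and $u_x(t)\le\bar u_x(\tau)$ whenever $\tau<\tau_x(t)$.

The similarity variables are defined, for $\tau=e^{-\theta}$, by
$$v_x(\theta)=\tau^m\bar u_x(\tau),\qquad w_x(\theta)=\tau^mA\bar T_x(\tau).$$
Since $mp=m+1$, for almost every $\theta$,
\begin{equation}\label{eq:ode}
w'=-mw+Av^p .
\end{equation}
The next theorem shows that $v$ is close to $w$, so that \eqref{eq:ode} is almost a closed ODE.

\begin{theorem}\label{th:ode}
Let $\alpha>1/2$. On $\mcg_n$, the following holds for every horizon $N\le n$, every regular site $x$, and all $\tau>0$ and $h\in(0,1]$.
\begin{enumerate}[(i)]
\item For $y\sim x$ and $t\in[0,N]$,
$$\bar T_y\big(e^h\tau_x(t)\big)-\frac{\Lambda}{4dh^2}\le T_y(t)\le\bar T_y\big(e^{-h}\tau_x(t)\big)+\frac{\Lambda}{4dh^2}.$$
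\item $A\bar T_x(e^h\tau)-\Lambda h^{-2}\le\bar u_x(\tau)\le A\bar T_x(e^{-h}\tau)+\Lambda h^{-2}+f_x(\tau)$.
\item If $x$ has a regular neighbor, then $\bar u_x(\tau)+\bar T_x(\tau)\le C\max(\Lambda,\tau^{-m})$.
\item If $B(x,1)$ is regular, $\tau=e^{-\theta}$ and $\Lambda\tau^m\le1$, then $v_x(\theta)+w_x(\theta)\le C$ and
$$|v_x(\theta)-w_x(\theta)|\le C(\Lambda\tau^m)^{1/3}+\tau^mf_x(\tau).$$
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{th:balance}}

Fix $1\le N\le n$ and a possible value $R$ of $R_N$, and set $M=|R|$. Let $\mathcal E$ be the set of oriented edges with an endpoint in $R$, so that $|\mathcal E|\le4dM$. For an interval of integers $I\subset\{1,\dots,N-1\}$, possibly empty, set
$$Y^\pm_{xy}(I)=\sum_{k\in I}\Ind_{X_k=x,\,X_{k\pm1}=y},\qquad Q_{xy}(I)=\sum_{k\in I}\Ind_{X_k=x}\frac{W_y(k)}{S_x(k)} .$$
The second sum is the earlier $Q_{xy}$, evaluated on $\bigcup_{k\in I}[k,k+1)$. For $(x,y)\in\mathcal E$, let
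$$a^\pm_{xy}=\max_{I,\lambda}\big[\lambda Y^\pm_{xy}(I)-(e^\lambda-1)Q_{xy}(I)\big]\ge0,$$
where $\lambda$ ranges over $\{1/j,-1/j:1\le j\le n\}$.

\smallskip
{\it Forward jumps.} Choose a pair $(I,\lambda)$ for each edge of $\mathcal E$, and add the corresponding brackets. The walk uses one oriented edge at each step. By successive conditioning and the inequality $1+r\le e^r$, the exponential of this sum has expectation at most one. There are at most $n^{CM}$ choices, so for all $r>0$,
\begin{equation}\label{eq:aplus}
\Pr\Big(\sum_{\mathcal E}a^+_{xy}\ge r\Big)\le n^{CM}e^{-r}.
\end{equation}

{\it Backward jumps.} On $\{R_N=R\}$ the pair $(X_N,Z_N)$ takes at most $n^{CM}$ values. Fix one of them, and let $\Pr'$ be the law of the following chain, run backwards from this value. Given $(X_k,Z_k)$, choose $X_{k-1}=y\sim X_k$ with probability proportional to $W(Z_k(y))$, and set $Z_{k-1}=Z_k-\Ind_{\{X_k\}}$. Here $W(j)=W(0)$ for $j<0$. The proof of \eqref{eq:aplus} gives $\Pr'(\sum a^-_{xy}\ge r)\le n^{CM}e^{-r}$.

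Let $\pi$ be a trajectory of the walk that ends at the chosen value. The forward and backward definitions of $Z_k$ agree along $\pi$, and
$$\Pr(\pi)=\prod_{k=1}^N\frac{W_{X_k}(k-1)}{S_{X_{k-1}}(k-1)},\qquad
\Pr'(\pi)=\prod_{k=1}^N\frac{W_{X_{k-1}}(k)}{S_{X_k}(k)} .$$
Since $W_{X_k}(k-1)\le W_{X_k}(k+1)$,
$$\frac{\Pr(\pi)}{\Pr'(\pi)}\le\frac{W_{X_N}(N-1)\,S_{X_N}(N)}{W_{X_0}(1)\,S_{X_0}(0)}\le Cn^2 .$$
Summing over the values of $(X_N,Z_N)$, we get
\begin{equation}\label{eq:aminus}
\Pr\Big(R_N=R,\ \sum_{\mathcal E}a^-_{xy}\ge r\Big)\le n^{CM}e^{-r}.
\end{equation}

{\it Proof of \eqref{eq:sumb}.} As $e^\lambda-1-\lambda\le\lambda^2$ on $[-1,1]$, we have $|Y^\pm_{xy}(I)-Q_{xy}(I)|\le Q_{xy}(I)/j+ja^\pm_{xy}$ for $1\le j\le n$. With $j=\max(1,\lceil\sqrt{Q_{xy}(I)}\rceil)$ this becomes
$$|Y^\pm_{xy}(I)-Q_{xy}(I)|\le(1+a^\pm_{xy})\Big(1+\sqrt{Q_{xy}(I)}\Big).$$
Both $Y^+_{xy}(I)$ and $Y^-_{yx}(I)$ count jumps from $x$ to $y$, and they differ by at most one. Passing to real intervals changes $Q_{xy}$ by a bounded amount. Therefore
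$$b_{xy}\le C(1+a^+_{xy}+a^-_{yx}).$$
Apply \eqref{eq:aplus} and \eqref{eq:aminus} with $r=cM\log^2n$ and $c$ small. There are at most $n^{CM}$ pairs $(N,R)$ with $|R|=M$. Summing over these pairs and over $M\ge1$ proves the first assertion.

\smallskip
{\it Proof of \eqref{eq:sync}.} Write $\omega$, $\tau_x$ and $\tau_y$ for the values at time $t$. We have
$$\tau_x-\tau_y=\int_t^N\frac{dQ_{xy}-dQ_{yx}}{\omega_{xy}}.$$
Let $I_j$, $j\ge0$, be the subinterval of $[t,N]$ on which $2^j\omega\le\omega_{xy}<2^{j+1}\omega$. Then $Q_{xy}(I_j)+Q_{yx}(I_j)\le2^{j+1}\omega(\tau_x+\tau_y)$. Since $1/\omega_{xy}$ is nonincreasing, the second mean value theorem bounds the modulus of the integral over $I_j$ by
$$\frac{b_{xy}}{2^j\omega}\Big(1+\sqrt{2^{j+1}\omega(\tau_x+\tau_y)}\Big).$$
Hence $|\tau_x-\tau_y|\le Cb_{xy}\big(\omega^{-1}+\sqrt{(\tau_x+\tau_y)/\omega}\big)$. If $\sqrt{\tau_x}+\sqrt{\tau_y}\ge\omega^{-1/2}$, we divide by this sum and obtain \eqref{eq:sync}. Otherwise \eqref{eq:sync} is trivial. \qed

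\subsection{Proofs of Lemma \ref{lem:level} and Theorem \ref{th:ode}}

\begin{proof}[Proof of Lemma \ref{lem:level}]
We use a martingale that is classical for VRRWs (see \cite{Tar}). Let $U(k)=\sum_{j<k}1/W(j)$. Since $2\alpha>1$, \eqref{eq:W} and our choice of $\beta$ give $W(k)^{1/p}=U(k)+O(1)$ and $\sum_jW(j)^{-2}<\infty$.

Fix $x$, and set $I_k=\Ind_{X_{k+1}=x}$ and $\pi_k=\Esp[I_k\mid\mcf_k]$. Then
$$\mathcal M_l:=U(Z_l(x))-U(\zeta(x))-AT_x(l)=\sum_{k<l}\frac{I_k-\pi_k}{W_x(k)} .$$
Let $\lambda=\pm W(0)/2$ and $\lambda_k=\lambda/W_x(k)$. The product $\prod_{k<l}(1+\lambda_k)^{I_k}e^{-\lambda_k\pi_k}$ is a positive supermartingale. Its logarithm is at least $\lambda\mathcal M_l-\lambda^2\sum_jW(j)^{-2}$, because $\log(1+r)\ge r-r^2$ for $|r|\le1/2$. Thus $\Pr(\sup_l|\mathcal M_l|\ge r)\le Ce^{-cr}$. We take $r=\frac12\log^2n$ and sum over $x\in B(X_0,n+1)$. For the other sites, \eqref{eq:level} is trivial.
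\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ode}]
(i) Let $\mathcal D$ be the set of $r\in[0,N]$ such that $\tau_y(r)\ge e^h\tau_x(r)$ or $\tau_y(r)\le e^{-h}\tau_x(r)$. On $\mathcal D$ we have $|\sqrt{\tau_x}-\sqrt{\tau_y}|\ge ch\sqrt{\tau_y}$. So \eqref{eq:sync} gives
$$W_y(r)\tau_y(r)\le C(1+b_{xy})^2h^{-2}\qquad\text{for }r\in\mathcal D.$$
Cut $\mathcal D$ into $O(\log n)$ pieces on which $W_y$ varies by a factor at most two. The $ds_y$-measure of a piece is at most the supremum of $\tau_y$ on it. Hence
$$\int_{\mathcal D}W_y\,ds_y\le C(1+b_{xy})^2h^{-2}\log n\le\frac{\Lambda}{4dh^2}.$$
The sets $\{r\ge t:\tau_y(r)\ge e^h\tau_x(t)\}$ and $\{r\le t:\tau_y(r)\le e^{-h}\tau_x(t)\}$ are contained in $\mathcal D$. This gives the two inequalities.

\smallskip
(ii) If $\tau<s_x(N)$, there is $t$ with $\tau_x(t)=\tau$ and $u_x(t)=\bar u_x(\tau)$. We sum (i) over $y$ and use \eqref{eq:level}, noting that $u_x(0)\le C$ when $x\notin F$. If $\tau\ge s_x(N)$, then $\bar u_x(\tau)=0$, and the lower bound follows from (i) with $t=0$.

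\smallskip
(iii) Let $y$ be a regular neighbor of $x$, and let $(x_k)_{k\ge0}=(x,y,x,y,\dots)$. Set $h_k=2^{-k}$, $\sigma_0=\tau$, $\sigma_{k+1}=e^{-2h_k}\sigma_k$ and $a_k=\bar u_{x_k}(\sigma_k)$. Then $\sigma_k\ge e^{-4}\tau$, and by (ii),
$$a_{k+1}\ge\bar T_{x_k}(e^{-h_k}\sigma_k)-4^k\Lambda\ge c\,2^{-k}\tau a_k^p-4^k\Lambda .$$
Let $\lambda=\max(4,2^m)$. If $a_0\ge\Lambda$ and $c\tau a_0^{p-1}\ge\lambda+1$, an induction gives $a_k\ge\lambda^ka_0$ for all $k$. This is impossible, since the levels are bounded up to time $N$. The bound on $\bar u_x$ follows, and by symmetry so does the bound on $\bar u_y$. Finally $\bar T_x(\tau)\le\bar u_y(\tau/e)+\Lambda$ by (ii).

\smallskip
(iv) The first claim follows from (iii). By (iii) again, $|\bar T_y(e^{\pm h}\tau)-\bar T_y(\tau)|\le Ch\tau^{-m}$ for $y\sim x$. It remains to take $h=(\Lambda\tau^m)^{1/3}$ in (ii).
\end{proof}

\section{The collapse transition}\label{sec:collapse}

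We assume $\alpha>1/2$, except in Section~\ref{sec:sub}.

\subsection{A Lyapunov function}\label{sec:lyap}

The ODE $w'=-mw+Aw^p$ has the Lyapunov function
$$\sum_x\Big(\frac{mp}q\,w_x^q-\frac12\,w_x^p\,(Aw^p)_x\Big).$$
A weighted version of it gives the following deterministic lemma, which is proved in the appendix.

\begin{lemma}\label{lem:lyap}
There is $\varepsilon_0=\varepsilon_0(p)\in(0,1/4]$ with the following property. Let $K\subset\Zd$ be finite. Let $w:[\theta_0,\infty)\to[0,C_0]^K$ be locally absolutely continuous, extended by zero outside $K$, and such that
$$w'=-mw+Aw^p+r\qquad\text{on }K.$$
For $z\in\Zd$ and $0\le\varepsilon\le\varepsilon_0$, set $\varphi_x=e^{-\varepsilon|x-z|}$, $\mu=4pqm^2\varepsilon^2$,
$$E(\theta)=\sum_{x\in K}\varphi_xw_x(\theta)^q,\qquad
\bar E=E(\theta_0)+\int_{\theta_0}^\infty e^{-\mu(\theta-\theta_0)}\sum_{x\in K}\varphi_x|r_x(\theta)|\,d\theta .$$
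Then, for all $\Theta\ge0$ and with $C$ depending only on $d$, $p$ and $C_0$,
\begin{enumerate}[(i)]
\item $E(\theta_0+\Theta)\le C\bar Ee^{\mu\Theta}$;
\item if $\varepsilon=0$, then $\sum_{x\in K}\sup_{[\theta_0,\theta_0+\Theta]}w_x^q\le C\bar E(1+\sqrt\Theta)$.
\end{enumerate}
\end{lemma}

We will apply it to the restriction of the similarity variable $w$ to a set $K$. By \eqref{eq:ode}, the error term is then
\begin{equation}\label{eq:r}
r_x=\sum_{y\sim x}\big(v_y^p-w_y^p\,\Ind_{y\in K}\big).
\end{equation}

\subsection{Heavy sites and peaks}\label{sec:peaks}

Informally, a peak is a site at which $w$ is of order one. The next lemma traces every heavy site back to an earlier peak within distance $\rho$.

\begin{lemma}\label{lem:peak}
There is $c_1>0$ such that the following holds on $\mcg_n$, for every horizon $N\le n$. Suppose that $B(x,\rho+1)$ is regular, that $B(x,\rho)\cap F=\emptyset$, and that $u_x(t)\ge e^{\rho^3}$ and $\tau_x(t)\ge n^{-3}$. Then there are $z\in B(x,\rho)$, $t'\le t$ and $\sigma<s_z(N)$ such that
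$$u_z(t')\ge e^{-C\rho^2}u_x(t),\qquad \sigma\ge e^{-2\rho}\tau_x(t),\qquad \sigma^m\le\frac C{u_z(t')},\qquad w_z(-\log\sigma)\ge c_1 .$$
\end{lemma}

\begin{proof}
Write $u=u_x(t)$ and $\tau=\tau_x(t)$. Assuming only that $u\ge e^{\rho^3/2}$ and $\tau\ge n^{-4}$, we first find $y\sim x$ and $t'\le t$ such that $u'=u_y(t')$ and $\tau'=\tau_y(t')$ satisfy
\begin{equation}\label{eq:step}
\tau'\ge\tau/e,\qquad u'\ge\frac{cu}{\log n},\qquad \tau'^mu'\ge(c\,\tau^mu)^{1/p}.
\end{equation}

Since $x\notin F$, \eqref{eq:level} provides $y\sim x$ with $T_y(t)\ge u/(3d)$. By Theorem~\ref{th:ode}-(i), $\bar T_y(\tau/e)\ge u/(4d)$. So the first time $t_1$ at which $T_y$ equals $u/(4d)$ satisfies $t_1\le t$ and $\tau_y(t_1)\ge\tau/e$. Now
$$\int_0^{t_1}u_y^p\,ds_y=\frac u{4d}\qquad\text{and}\qquad\int_{\tau/e}^{Cn}\Big[\Big(\frac\tau\sigma\Big)^m+\frac1{\log n}\Big]\frac{d\sigma}\sigma\le C .$$
Hence there is $t'\le t_1$ for which
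$$\tau'u'^p\ge cu\Big[\Big(\frac\tau{\tau'}\Big)^m+\frac1{\log n}\Big].$$
The first inequality of \eqref{eq:step} is clear. The third one follows on multiplying by $\tau'^m$.

For the second one, note that $\bar T_y(\tau'/2)\ge\tau'u'^p/2\ge cu/\log n$, which is much larger than $\Lambda$. By Theorem~\ref{th:ode}-(iii), $1/\tau'\ge(cu/\log n)^{p-1}$. Thus $u'^p\ge(cu/\log n)^p$, and \eqref{eq:step} is proved.

We repeat this step $\rho$ times. The level is divided by at most $e^{C\rho^2}$ and the remaining time by at most $e^\rho$, so the assumptions of the step stay valid. We reach a site $z$ and a time $t'$ with
$$\tau_z(t')^mu_z(t')\ge c\,(n^{-3m})^{p^{-\rho}}\ge c .$$
Let $\sigma=\tau_z(t')/2$. Then $\bar u_z(\sigma)\ge u_z(t')$, so $v_z(-\log\sigma)\ge c$. Theorem~\ref{th:ode}-(iii) gives $\sigma^m\le C/u_z(t')$. In particular $\Lambda\sigma^m=o(1)$, and Theorem~\ref{th:ode}-(iv) gives the bound on $w_z$.
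\end{proof}

\subsection{Proof of Theorem \ref{th:trap}}\label{sec:trap}

Let $n_0$ be a large multiple of four. With a probability bounded below in terms of $n_0$, the walk makes its first $n_0$ steps on a single edge. We restart it at that time. Then $F$ consists of the two ends of this edge, $\zeta\le n_0$ and $\zeta(X_0)\ge n_0/2$. For the restarted walk, set
$$N_*=\inf\big\{k\ge0:|R_k|+1>(\log(k\vee n_0))^{2/3}\big\}.$$
It suffices to prove that $\Pr(N_*=\infty)\ge1/2$. No constant below depends on $n_0$.

For $n\ge n_0$ and $N\le n\wedge N_*$ we have $|R_N|\le(\log n)^{2/3}$. On $\mcg_n$, all sites are thus regular for the horizon $N$.

\subsubsection{The clocks slow down}

Set $a=(p-1)/(5q)$.

\begin{lemma}\label{lem:slow}
With probability at least $1/2$, the event $\mcg_n$ holds for all $n\ge n_0$, and
\begin{equation}\label{eq:slow}
s_x(N_*)-s_x(t)\le C(t\vee n_0)^{-a}\qquad\text{for all }x\in\Zd\text{ and }t<N_*.
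\end{equation}
\end{lemma}

\begin{proof}
Let $n=n_j=2^jn_0$ and $g=\exp((\log n)^{1/4})$. If $j=0$, let $k=0$. Otherwise let $k$ be the first integer time $k\ge n/4$ with $Z_k(X_k)\ge\sqrt n$. Let $\mcb_j$ be the event that for some $k\le l<n$, the number $i=|\{X_k,\dots,X_l\}|$ is at most $\log n$ and
$$s_{X_l}(l+1)-s_{X_l}(k)\le n^{-2a}g^{2i-2},\qquad \omega_{X_lX_{l+1}}(l)<n^{2a}g^{1-2i}.$$
On $\{X_l=x\}$, the increment $s_x(l+1)-s_x(l)$ is $\mcf_l$-measurable, and the conditional probability of a jump to $y$ is $\omega_{xy}(l)$ times this increment. For a given $i$, the increments compatible with the first inequality add up to at most $i\,n^{-2a}g^{2i-2}$. Therefore
$$\Pr(\mcb_j)\le\sum_{i\le\log n}\frac{2di}g\le\frac{2d\log^2n}g .$$
For $n_0$ large, with probability at least $1/2$, no $\mcb_j$ occurs and all $\mcg_n$, $n\ge n_0$, occur. We work on this event.

Take $n=n_j$ and the horizon $N=n\wedge N_*$, and suppose that $k<N$. Let $x_0,x_1,\dots$ be the sites visited during $[k,N]$, in order of appearance. We claim that
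$$\tau_{x_i}(k)\le n^{-2a}g^{2i}.$$
For $i=0$ this follows from Theorem~\ref{th:ode}-(iii), since $u_{x_0}(k)\ge cn^{1/(2q)}$. Let $x_i$ be first reached at time $l+1$, from the site $x$. By induction $\tau_x(k)\le n^{-2a}g^{2i-2}$. As $\mcb_j$ does not occur, $\omega_{xx_i}(l)\ge n^{2a}g^{1-2i}$. Then \eqref{eq:sync} gives
$$\tau_{x_i}(k)=\tau_{x_i}(l)\le2\tau_x(l)+\frac{\Lambda}{\omega_{xx_i}(l)}\le n^{-2a}g^{2i},$$
which proves the claim. Since $i\le(\log n)^{2/3}$, we have $g^{2i}\le n^a$. Thus $\tau_x(k)\le n^{-a}$ for every $x$.

If $j\ge1$ and $N_*>n/2$, the walk visits at most $\log n$ sites during $[n/4,n/2]$, so $k\le n/2$. With $n_{-1}=0$, we have shown that
$$s_x(n_j\wedge N_*)-s_x(n_{j-1}\wedge N_*)\le n_j^{-a}\qquad\text{for all }j\ge0.$$
Summing over $j$ gives \eqref{eq:slow}.
\end{proof}

\subsubsection{Counting the peaks}

Suppose that the event of Lemma~\ref{lem:slow} holds and that $N_*<\infty$. Take $N=N_*$ and $n=N\vee n_0$, and set $t_0=\lfloor e^{\rho^4}\rfloor<n$. Let $F'=F\cup R_{t_0}$ if $t_0>n_0$, and $F'=F$ otherwise. In both cases $|F'|\le\rho^3$, and by \eqref{eq:slow},
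$$s_x(N)\le\tau_0:=Ct_0^{-a}\qquad\text{for all }x\notin F'.$$

Apply Lemma~\ref{lem:lyap} with $\varepsilon=0$, $\theta_0=-\log\tau_0$, and $K$ the set of sites within distance one of $R_N$. Both $v$ and $w$ vanish outside $K$, and they are bounded for $\theta\ge\theta_0$. Since $\bar T(\tau_0)$ vanishes outside $F'$, we have $E(\theta_0)\le C\rho^3$. By \eqref{eq:r} and Theorem~\ref{th:ode}-(iv),
$$\int_{\theta_0}^\infty\sum_{x\in K}|r_x|\,d\theta\le C(\Lambda\tau_0^m)^{1/3}\log n+C\sum_{x\in F}u_x(0)\,\big(\tau_0\wedge s_x(N)\big)^m\le C .$$
The last bound holds because $\tau^mu_x(0)\le\tau^m\bar u_x(\tau)\le C$ for $\tau<\tau_0\wedge s_x(N)$. So $\bar E\le C\rho^3$. By Lemma~\ref{lem:lyap}-(ii), the set
$$P=\big\{z:w_z(\theta)\ge c_1\text{ for some }\theta\in[\theta_0,\theta_0+3\log n]\big\}$$
has at most $C\rho^3\sqrt{\log n}$ elements.

Let $x\in R_{N-1}$ be at distance more than $\rho+1$ from $F'$, and let $k<N$ be the time of a visit to $x$. Then $W_x(k)S_x(k)\ge1/\tau_0$, so some $x'\in B(x,1)$ has $u_{x'}(k)\ge c\tau_0^{-1/(2p)}\ge e^{\rho^3}$. As $x'\notin F$, this site has been visited. At the time $t\le k$ of its last visit it had the same level, and $\tau_{x'}(t)\ge n^{-2}$.

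Lemma~\ref{lem:peak}, applied to $x'$ and $t$, yields $z\in B(x,\rho+1)$ and $\sigma$. Since $z\notin F'$, we have $n^{-3}\le\sigma<s_z(N)\le\tau_0$, so $z\in P$. Every site of $R_{N-1}$ is thus within distance $\rho+1$ of $F'\cup P$, and
$$|R_N|+1\le C\rho^{d+3}\sqrt{\log n}<(\log n)^{2/3}.$$
This contradicts the definition of $N_*$, and Theorem~\ref{th:trap} is proved. \qed

\subsection{The neighborhood of a peak}\label{sec:halo}

We return to the walk of Theorem~\ref{th:main}, for which $F=\emptyset$, and take the horizon $N=n$. Fix $\eta\in(0,1/2)$ and set
$$H=n^\eta,\qquad t_x=\inf\{k:u_x(k)\ge H\}.$$
We call $x$ {\it marked} if $t_x<n$, and we then set $\kappa(x)=\tau_x(t_x)\in[n^{-2},Cn]$. Note that
\begin{equation}\label{eq:mark}
\bar u_x(\tau)\ge H\quad\Longrightarrow\quad x\text{ is marked and }\kappa(x)\ge\tau .
\end{equation}

The next proposition says that a site marked at the edge of the range lies close to a large ball on which $\kappa$ is much larger.

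\begin{proposition}\label{prop:halo}
Fix $\delta\in(0,1)$ and $L\ge1$. On $\mcg_n$, let $y$ be a marked site with a neighbor outside $R_{t_y}$, and suppose that $B(y,2\rho^2)$ is regular. Then there is $z\in B(y,\rho+1)$ with $t_z<t_y$, such that every $x\in B(z,(1-\delta)\rho)$ is marked and satisfies $\kappa(x)\ge e^{L\rho}\kappa(y)$.
\end{proposition}

\begin{proof}
{\it Step 1: there is a high peak near $y$.} By \eqref{eq:level} at the unvisited neighbor, $T_y(t_y)\le\log^2n$. On the other hand, $y$ is visited at least $cH^q$ times before $t_y$. Cut $[0,t_y)$ into $O(\log n)$ intervals on which $S_y$ and $W_yS_y$ vary by a factor at most two. One of them contains $V\ge cH^q/\log n$ visits to $y$. If $k$ is the time of the first of these visits, then
$$\frac V{2S_y(k)}\le\log^2n\qquad\text{and}\qquad\tau_y(k)\ge\frac V{2W_y(k)S_y(k)} .$$

Let $y'$ be a neighbor of $y$ of largest weight at time $k$. The first inequality gives $u_{y'}(k)\ge H^{q/p}n^{-o(1)}$. The second gives $\omega_{yy'}(k)\tau_y(k)\ge V/(4d)$, so that by \eqref{eq:sync},
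$$\tau_{y'}(k)\ge\tau_y(k)/4\ge\kappa(y)/4.$$
Lemma~\ref{lem:peak} now yields $z\in B(y,\rho+1)$ with $u_z(k)\ge H^{q/p}n^{-o(1)}\ge H$, so that $t_z<t_y$. It also yields $\sigma$ such that
\begin{equation}\label{eq:sigma}
\sigma\ge e^{-3\rho}\kappa(y),\qquad\sigma^m\le H^{-q/p}n^{o(1)},\qquad w_z(-\log\sigma)\ge c_1 .
\end{equation}

{\it Step 2: the peak has moved slowly.} Set $\Theta=(L+5)\rho$ and $\theta_0=-\log\sigma-\Theta$. Since $q>p$, \eqref{eq:sigma} gives
\begin{equation}\label{eq:small}
\Lambda e^{-m\theta_0}\le n^{-\eta}.
\end{equation}
Apply Lemma~\ref{lem:lyap} on $K=B(z,\rho^2)$, with a fixed $\varepsilon>0$ so small that $\mu(L+5)\le\varepsilon\delta/4$. This is possible because $\mu$ is quadratic in $\varepsilon$.

By \eqref{eq:r}, \eqref{eq:small} and Theorem~\ref{th:ode}-(iv), we have $|r_x|\le Cn^{-\eta/3}$ when $|x-z|<\rho^2$, and $|r_x|\le C$ when $|x-z|=\rho^2$. Hence $\bar E\le E(\theta_0)+e^{-\rho}$. Since $E(\theta_0+\Theta)\ge c_1^q$, Lemma~\ref{lem:lyap}-(i) gives
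$$E(\theta_0)\ge ce^{-\varepsilon\delta\rho/4}.$$
The sites outside $B(z,\delta\rho/2)$ contribute at most $C\rho^{2d}e^{-\varepsilon\delta\rho/2}$ to $E(\theta_0)$. So some $z'\in B(z,\delta\rho/2)$ has $w_{z'}(\theta_0)^q\ge e^{-\rho}$. By Theorem~\ref{th:ode}-(iv), $v_{z'}(\theta_0)\ge e^{-\rho}$.

\smallskip
{\it Step 3: the peak raises its neighborhood.} For regular sites $x\sim x'$, Theorem~\ref{th:ode}-(ii) with $h=1$ gives
$$\bar u_{x'}(e^{-2}\tau)\ge\bar T_x(\tau/e)-\Lambda\ge\tfrac12\tau\bar u_x(\tau)^p-\Lambda.$$
By \eqref{eq:small}, for $\theta\ge\theta_0$ this implies $v_{x'}(\theta+2)\ge cv_x(\theta)^p-n^{-\eta}$. Let $j=|x-z'|\le(1-\delta/2)\rho$. An induction on $j$ gives
$$v_x(\theta_0+2j)\ge(ce^{-\rho})^{p^j}\ge\exp\big(-C\rho(\log n)^{1-\delta/2}\big)=n^{-o(1)},$$
the term $n^{-\eta}$ being negligible at each step.

For $\tau=\sigma e^{\Theta-2j}$, \eqref{eq:sigma} then shows that $\bar u_x(\tau)\ge H^{q/p}n^{-o(1)}\ge H$ and that $\tau\ge e^{L\rho}\kappa(y)$. We conclude by \eqref{eq:mark}, since $B(z,(1-\delta)\rho)\subset B(z',(1-\delta/2)\rho)$.
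\end{proof}

\subsection{Corridors}\label{sec:corridors}

Set $r_n=\lceil(\log n)^{2/3}\rceil+1$, and let $x_0\in R_{n-1}$.

\begin{definition}
A {\rm corridor} to $x_0$ is a finite connected set $\Gamma\supset B(x_0,r_n)$. Its {\rm length} is $|\Gamma\setminus B(x_0,r_n)|$. We denote by $\nu(\Gamma)<n$ the first time at which the walk is within distance one of $\Gamma$. The corridor is {\rm closed} if some site $y$ within distance two of $\Gamma$ has $t_y<\nu(\Gamma)$. Otherwise it is {\rm open}.
\end{definition}

\begin{proposition}\label{prop:corridor}
On $\mcg_n$, if $x_0\in R_{n-1}$ and $B(x_0,\log n)$ is regular, there is an open corridor to $x_0$ of length at most $\eta\log n$.
\end{proposition}

\begin{proof}
Set $J=9^d$, $\delta_1=1/(10J)$, $\delta=4^{-J-1}\delta_1$ and $L=20(J+1)/\eta$. Suppose that all corridors of length at most $\eta\log n$ are closed.

For such a corridor $\Gamma$, let $y(\Gamma)$ be the site with smallest $t_y$ among those within distance two of $\Gamma$. It is visited before time $\nu(\Gamma)$, so it is at distance exactly two from $\Gamma$. It therefore has a neighbor that is still unvisited when it is marked. Let $z(\Gamma)$ be the site given by Proposition~\ref{prop:halo}.

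Since $t_{z(\Gamma)}<t_{y(\Gamma)}$, every closed corridor $\Gamma'$ satisfies
\begin{equation}\label{eq:new}
\Gamma'\supset\Gamma\cup\{z(\Gamma)\}\quad\Longrightarrow\quad y(\Gamma')\text{ is within distance two of }\Gamma'\setminus\Gamma .
\end{equation}
Let $V_k$ be the set of sites that are not marked, or are marked with $\kappa\ge n^{-2}e^{kL\rho}$. Then $\Zd=V_0\supset V_1\supset\cdots$, and by Proposition~\ref{prop:halo},
\begin{equation}\label{eq:up}
y(\Gamma)\in V_k\quad\Longrightarrow\quad B(z(\Gamma),(1-\delta)\rho)\subset V_{k+1}.
\end{equation}

Say that $\Gamma$ has rank $k$ if $B(y(\Gamma),\delta_1\rho)\subset V_k$. The corridor $B(x_0,r_n)$ has rank $0$. As $y(\Gamma)$ is marked and $\kappa\le Cn$, no rank exceeds $4\log n/(L\rho)$. We will show that a corridor of rank $k$ can be extended to one of rank $k+1$ by adding at most $(J+1)(\rho+3)$ sites. This is a contradiction, because
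$$(J+1)(\rho+3)\Big(\frac{4\log n}{L\rho}+1\Big)\le\eta\log n .$$

Let $\Gamma_0$ have rank $k$. We build corridors $\Gamma_0\subset\Gamma_1\subset\cdots$, and write $y_j=y(\Gamma_j)$, $z_j=z(\Gamma_j)$ and $d_j=4^{-j}\delta_1\rho$. As long as the construction has not stopped, we maintain
\begin{equation}\label{eq:inv}
B(y_j,d_j)\subset V_k,\qquad|y_j-y_0|\le3j\delta_1\rho,\qquad z_0,\dots,z_{j-1}\in\Gamma_j .
\end{equation}
This is true for $j=0$. Suppose that it is true for some $j\le J$. By \eqref{eq:up}, the ball $B_j=B(z_j,(1-\delta)\rho)$ lies in $V_{k+1}$.

\smallskip
\noindent\textbf{Case 1: $|z_j-z_i|\le\rho/2$ for some $i<j$.} Add to $\Gamma_j$ a shortest path from $z_i$ to $z_j$. By \eqref{eq:new}, $|y_{j+1}-z_j|\le\rho/2+2$. So $B(y_{j+1},\delta_1\rho)\subset B_j$, the corridor $\Gamma_{j+1}$ has rank $k+1$, and we stop.

\smallskip
\noindent\textbf{Case 2: $|z_j-z_i|>\rho/2$ for all $i<j$.} Add to $\Gamma_j$ a site joining it to $y_j$, and a shortest path from $y_j$ to $z_j$. By \eqref{eq:new}, $y_{j+1}$ is within distance three of a point of this path. Let $\ell$ be the distance from that point to $y_j$. Then $|y_{j+1}-y_j|\le\ell+3$ and $|y_{j+1}-z_j|\le\rho+4-\ell$. Thus
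$$B(y_{j+1},d_j-\ell-3)\subset V_k\qquad\text{and}\qquad B(y_{j+1},\ell-\delta\rho-4)\subset B_j\subset V_{k+1}.$$
If $\ell\ge2\delta_1\rho$, the second inclusion shows that $\Gamma_{j+1}$ has rank $k+1$, and we stop. Otherwise $|y_{j+1}-y_j|\le3\delta_1\rho$. The larger of the two radii is at least $(d_j-\delta\rho-7)/2$, and this is at least $d_{j+1}$ because $d_j\ge4\delta\rho$. So \eqref{eq:inv} holds for $j+1$.

\smallskip
If Case 2 occurred for all $j=0,\dots,J$, the ball $B(y_0,2\rho)$ would contain $9^d+1$ points at mutual distances larger than $\rho/2$. A comparison of volumes in $\mathbb R^d$ excludes this. So the construction stops after at most $J+1$ steps, each of which adds at most $\rho+3$ sites.
\end{proof}

\subsection{Proof of Theorem \ref{th:main}}\label{sec:end}

\subsubsection{The case $\alpha>1/2$}

Let $C_1\ge1$ be a large constant depending only on $d$ and $W$. Call a time $k<n$ {\it favorable} if $X_k$ is visited for the first time and
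$$\Pr\big(|R_n\setminus R_k|\le\log n\mid\mcf_k\big)\ge n^{-C_1\eta}.$$

\begin{lemma}\label{lem:fav}
If $\Gamma$ is an open corridor to $x_0$ of length at most $\eta\log n$, then $\nu=\nu(\Gamma)$ is favorable.
\end{lemma}

\begin{proof}
We use two properties of the trajectory up to time $\nu$. First, $X_\nu$ is the only visited site within distance one of $\Gamma$, and it has been visited once. Second, all the neighbors of $X_\nu$ have level less than $H$.

There is a self-avoiding path from $X_\nu$ to $x_0$, of length at most $\eta\log n+r_n+1$, whose other sites lie in $\Gamma$. Given the trajectory up to time $\nu$, the walk takes the first step of this path with probability at least $cH^{-p}$. It takes each further step with probability at least $W(0)/(2dW(1))$. On arrival at $x_0$, all the local times in $B(x_0,r_n)$ are at most one.

From then on, and until it leaves $B(x_0,r_n-1)$, the walk moves as if all its initial local times were at most one. By Theorem~\ref{th:trap}, with probability at least $c_*$ it visits at most $(\log n)^{2/3}$ sites during the next $n$ steps, and in particular it does not leave this ball. Altogether, fewer than $\log n$ new sites are visited, with probability at least $n^{-C_1\eta}$.
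\end{proof}

We may assume that $\gamma<1$. Take $\eta=\gamma/(4C_1)$. Suppose that $\mcg_n$ holds and that $M=|R_n|\ge n^\gamma$. By \eqref{eq:sumb}, at most $2M(\log n)^{-d-2}$ sites are not regular. So $B(x_0,\log n)$ is regular for at least $M/2$ sites $x_0\in R_{n-1}$.

By Proposition~\ref{prop:corridor} and Lemma~\ref{lem:fav}, each such $x_0$ lies within distance $\log n$ of the position of the walk at a favorable time. Hence there are at least $cn^\gamma(\log n)^{-d}$ favorable times.

Let $k_1<k_2<\cdots$ be the favorable times, with $k_j=\infty$ if there are fewer than $j$ of them. They are stopping times, and each finite one adds a site to the range. With $l=\lfloor\log n\rfloor+1$, we thus have
$$\Pr(k_{j+l}<\infty\mid\mcf_{k_j})\le1-n^{-\gamma/4}\qquad\text{on }\{k_j<\infty\}.$$
The probability of having $cn^\gamma(\log n)^{-d}$ favorable times is therefore at most $\exp(-n^{\gamma/2})$, and
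$$\Pr(|R_n|\ge n^\gamma)\le\Pr(\mcg_n^c)+\exp(-n^{\gamma/2})\le e^{-c\log^2n}.$$
The Borel--Cantelli lemma and the bound $|R_n|\le n+1$ give the rest of assertion \eqref{main:sup}.

\subsubsection{The case $\alpha<1/2$}\label{sec:sub}

Suppose that \eqref{eq:sumb} holds, take $N=n$, and set $M=|R_n|$. We may assume that $M\le n/2$. Let $x$ be a most visited site, and $Z=Z_n(x)\ge n/M$. Each visit to $x$ before time $n$ increases $s_x$ by at least $1/(2dW(Z)^2)$. So $s_x(n)\ge c(n/M)^{1-2\alpha}$.

A self-avoiding path with at most $M$ edges joins $x$ to an unvisited site, where $s(n)=0$. Summing \eqref{eq:sync} with $t=0$ along this path gives $\sqrt{s_x(n)}\le CM\log^2n$. Hence
$$M^{3-2\alpha}\ge c\,n^{1-2\alpha}(\log n)^{-4}.$$
Since $3-2\alpha>2$, assertion \eqref{main:sub} follows. \qed

\section*{Appendix: Proof of Lemma \ref{lem:lyap}}

All sums are over $K$. Set $G=Aw^p-mw$ and
$$\mathcal J=\sum_x\varphi_x\Big(\frac{mp}qw_x^q-\frac12w_x^p(Aw^p)_x\Big),\qquad
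D=\sum_x\varphi_xw_x^{p-1}G_x^2,\qquad\chi=\sum_x\varphi_x|r_x| .$$
Since $w$ is bounded and $2p>q$, we have $|\mathcal J|\le CE$.

Substituting $Aw^p=G+mw$ and using $m(p-1)=1$, we find
$$2q\mathcal J=E-q\sum_x\varphi_xw_x^pG_x.$$
Moreover $E'=q\sum\varphi_xw_x^p(G_x+r_x)$, and $\sum\varphi_xw_x^p|G_x|\le\sqrt{ED}$ by the Cauchy--Schwarz inequality. Therefore
\begin{equation}\label{eq:EJ}
E-E'\le2q\mathcal J+C\chi\qquad\text{and}\qquad E\le4q\mathcal J+q^2D .
\end{equation}

The partial derivative of $\mathcal J$ with respect to $w_x$ is $-p\varphi_xw_x^{p-1}(G_x+g_x)$, where
$$g_x=\frac12\sum_{y\sim x}\Big(\frac{\varphi_y}{\varphi_x}-1\Big)w_y^p,\qquad|g_x|\le\varepsilon(Aw^p)_x\le\varepsilon(|G_x|+mw_x).$$
For $\varepsilon\le1/4$ we have $(G_x+g_x)G_x\ge\frac12G_x^2-\varepsilon^2m^2w_x^2$. Hence
$$\mathcal J'\le-\frac p2D+pm^2\varepsilon^2E+C\chi .$$
Choose $\varepsilon_0\le1/4$ so small that $m^2q^2\varepsilon^2\le1/4$ and $\mu\le1/2$. The second inequality of \eqref{eq:EJ} then gives
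\begin{equation}\label{eq:J}
\mathcal J'\le-\frac p4D+\mu\mathcal J+C\chi .
\end{equation}

By Gronwall's lemma, $\mathcal J(\theta)\le C\bar Ee^{\mu(\theta-\theta_0)}$. As $E$ is bounded, the first inequality of \eqref{eq:EJ} gives
$$E(\theta)=\int_\theta^\infty e^{\theta-\vartheta}(E-E')(\vartheta)\,d\vartheta
\le\int_\theta^\infty e^{\theta-\vartheta}\big(2q\mathcal J+C\chi\big)(\vartheta)\,d\vartheta\le C\bar Ee^{\mu(\theta-\theta_0)} .$$
This is (i).

Let now $\varepsilon=0$. Then $E\le C\bar E$ and $|\mathcal J|\le C\bar E$ at all times, and \eqref{eq:J} gives $\int_{\theta_0}^\infty D\le C\bar E$. Consequently
$$\sum_x\sup_{[\theta_0,\theta_0+\Theta]}w_x^q\le E(\theta_0)+\int_{\theta_0}^{\theta_0+\Theta}\big(q\sqrt{ED}+C\chi\big)\,d\theta\le C\bar E(1+\sqrt\Theta),$$
which is (ii). \qed

\end{document}
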